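\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\w}{\omega}
\newcommand{\e}{\epsilon}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Streamline-Averaged Navier--Stokes Equations]{Planar Viscous Eddies on the Diffusive Time Scale: a Study of the Streamline-Averaged Navier--Stokes Equations}
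\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the vanishing viscosity limit of the two-dimensional Navier--Stokes equations on the time scale $1/\nu$, near an Arnold-stable steady flow with one stagnation point. The domain is smooth, bounded and simply connected, the vorticity vanishes on its boundary, and no symmetry is assumed. The fluid drifts through a family of steady Euler flows, following a diffusion equation in the area variable coupled to an elliptic equation. We derive this system, prove that it is well-posed, and justify it with the optimal error $O(\nu)$. We also give a class of data for which the description holds for all times.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

At high Reynolds number, planar flows tend to form coherent eddies which are nearly steady for the Euler equations. The viscosity $\nu$ then reshapes these eddies over times of order $1/\nu$. When the vorticity vanishes on the boundary, the inviscid limit on bounded time intervals is classical \cite{Lio69,Bar72}. Near a steady flow, however, Gr\"onwall's inequality only reaches times of order $\log(1/\nu)$; see \cite{HHY26} regarding separation on that scale. Times of order $1/\nu$ have been reached near shear flows, radial vortices and eigenfunctions, for instance in \cite{BMV16,GW05,FS84}. In all these cases the reference vorticity solves the heat equation. For concentrated vortices with nearly radial cores, Arnold's variational principle \cite{Arn66} gives very long times, during which $\sqrt{\nu t}$ remains small compared with the size of the configuration \cite{GS24b,DG24}.

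For a general steady flow, the heat equation leaves the set of steady flows at once, and one expects the diffusion to be averaged over streamlines. This is known for a passive scalar \cite{RY83,FW94,Nak96}. Its time-independent form is the Prandtl--Batchelor theory \cite{Bat56,GXX26}, and a formal model of the same type is used for plasmas \cite{GH70}. But the vorticity determines the streamlines over which it is averaged. As far as we know, both the solvability of the resulting nonlinear system and the convergence to it have remained open. Gallay and \v{S}ver\'ak \cite[Section 1]{GS24a} proposed extending Arnold's method to viscous flows that are less symmetric and less explicit than the Oseen vortex. They also pointed out an obstacle: viscosity destroys the constraints under which Arnold's quadratic form is definite.

We settle this problem for eddies with a single stagnation point. Our goals are:
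\begin{enumerate}[(i)]
\item to derive the streamline-averaged equations formally (Subsection \ref{ss:formal});
\item to solve them for as long as the eddy keeps its stability and its streamline pattern (Theorem \ref{thm:wp}, Sections \ref{s:apriori} and \ref{s:exist});
\item to prove that they approximate the Navier--Stokes equations on the time scale $1/\nu$, with a sharp error bound (Theorem \ref{thm:just}, Section \ref{s:just});
\item to exhibit data for which the approximation is uniform for all times (Theorem \ref{thm:global}, Section \ref{s:global}).
\end{enumerate}

The central difficulty is that, in the slow time $\tau=\nu t$, the nonlinear term carries a factor $1/\nu$. To remove it we adapt the method that Strain and Wong \cite{SW15}, building on \cite{Bre03,MW12}, used for ideal flows in a thin tube. They take an area as the independent variable, impose a sign condition on the derivative of the vorticity in this variable, and fit a convex function to the limit solution so that the singular term cancels. Here the area is the one enclosed by an unknown streamline, and the convex function depends on $\tau$.

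Two further ingredients are needed. The moving convex function produces an error which is linear in the perturbation. We show that this error is a time derivative of size $\nu$, up to harmless terms; see \eqref{e:key} and \eqref{e:linear}. Moreover, the entropy is indefinite. We repair this with the squares of finitely many Casimir functionals, a device from inviscid stability theory \cite{WG98,Lin04}, and control their viscous drift by the dissipation.

Section \ref{s:main} contains the model and the main results. Sections \ref{s:apriori} and \ref{s:exist} treat the averaged equations, Section \ref{s:just} the limit $\nu\to0$, and Section \ref{s:global} the global solutions. The appendices collect properties of the area variable and the linear parabolic theory that we quote.

Concerning notation, $\|\cdot\|$ is the $L^2(\Omega)$ norm, and $\int$ without a domain is the integral over $\Omega$. We put $\{f,g\}:=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g$, and write $\cG$ for the inverse of $-\Delta$ with Dirichlet conditions. The space $H^1_0$ is normed by $\|\nabla\cdot\|$. Subscripts $\tau$ and $a$ denote derivatives. The positive constants $c$ and $C$ can change from line to line, and never depend on $\nu$.

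\section{Formal Derivation and Main Results}\label{s:main}

We derive the model in Subsection \ref{ss:formal}, and state the theorems in Subsection \ref{ss:results}.

\subsection{Formal Derivation}\label{ss:formal}
Let $\Omega\subset\R^2$ be a smooth, bounded and simply connected domain. In the slow time $\tau=\nu t$, the Navier--Stokes equations with the free boundary condition read
\begin{equation}\label{e:NS}
\left\{\begin{aligned}
\partial_\tau\w_\nu+\nu^{-1}\{\w_\nu,\psi_\nu\}&=\Delta\w_\nu&&\text{in }\Omega\\
-\Delta\psi_\nu&=\w_\nu&&\text{in }\Omega\\
\w_\nu=\psi_\nu&=0&&\text{on }\partial\Omega.
\end{aligned}\right.
\end{equation}
The velocity is $(\partial_2\psi_\nu,-\partial_1\psi_\nu)$. It is classical that each $\w_\nu(0)\in L^2$ gives a unique solution in $C([0,\infty);L^2)\cap L^2(0,\infty;H^1_0)$, see \cite{Lio69,Bar72}. It is smooth for $\tau>0$ by parabolic regularity.

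Let $\cM$ be the set of $\psi\in C^2(\Ob)$ which vanish on $\partial\Omega$, are positive in $\Omega$, and have exactly one critical point $x_\psi$ in $\Ob$, this point being nondegenerate. We give $\cM$ the $C^2$ topology; it is open among the functions vanishing on $\partial\Omega$. For $\psi\in\cM$, the \emph{area variable} is
\[
A(x)=A_\psi(x):=|\{\psi>\psi(x)\}|\in I:=[0,|\Omega|].
\]
For $a>0$, the set $\{A=a\}$ is a closed streamline. Let $\Psi(a)$ be the value of $\psi$ on it, and define its period and the average over it by
\[
T(a):=\oint_{A=a}\frac{dl}{|\nabla\psi|},\qquad
\av{\phi}(a):=\frac1{T(a)}\oint_{A=a}\frac{\phi\,dl}{|\nabla\psi|}.
\]
The coarea formula gives
\begin{equation}\label{e:coarea}
\Psi_a=-\frac1T,\qquad\nabla A=-T(A)\nabla\psi,\qquad\int U(A)\phi=\int_IU\av\phi\,da.
\end{equation}
Functions of $a$ will also be regarded as functions on $\Omega$, through $A$. The operator $P\phi:=\av\phi(A)$ is an orthogonal projection on $L^2$ and a contraction on every $L^p$. We put $Q:=1-P$.

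Now insert $\w_\nu=\w+\nu\w^{(1)}+\cdots$ into \eqref{e:NS}, and suppose that $\psi:=\cG\w\in\cM$. The leading order gives $\{\w,\psi\}=0$, so $\w=W(\tau,A)$ for some profile $W$. The next order gives
\[
\w_\tau+\{\w^{(1)},\psi\}+\{\w,\cG\w^{(1)}\}=\Delta\w.
\]
Both brackets are derivatives along streamlines, so their averages vanish. Lemma \ref{lem:area}(ii) gives $\av{\w_\tau}=W_\tau$, and the divergence theorem gives
\begin{equation}\label{e:avLap}
\av{\Delta\w}=(KW_a)_a,\qquad K:=\oint_{A=a}|\nabla A|\,dl=T(a)\int_0^aW\,da'.
\end{equation}
We arrive at the \emph{streamline-averaged equations}
\begin{equation}\label{e:AV}
\left\{\begin{aligned}
W_\tau&=(KW_a)_a&&\text{in }I\\
-\Delta\psi&=W(\tau,A_\psi)=:\w&&\text{in }\Omega\\
W|_{a=|\Omega|}&=0,\quad\psi|_{\partial\Omega}=0.
\end{aligned}\right.
\end{equation}

The coefficient $K$ vanishes at $a=0$. To remove this degeneracy, let $D$ be the disc $\{\pi|y|^2<|\Omega|\}$, and put $U^\sharp(y):=U(\pi|y|^2)$ for a function $U$ on $I$. The first equation of \eqref{e:AV} becomes
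\begin{equation}\label{e:disc}
W^\sharp_\tau=\dv(\kappa^\sharp\nabla W^\sharp),\qquad
\kappa:=\frac K{4\pi a},\qquad
\kappa^\sharp(y)=\frac{T^\sharp(y)}{4\pi}\int_0^1W^\sharp(\sqrt s\,y)\,ds.
\end{equation}
Since $K=\oint|\nabla\psi|^{-1}dl\,\oint|\nabla\psi|\,dl$, the Cauchy--Schwarz and isoperimetric inequalities give $\kappa\ge1$.

\subsection{Main Results}\label{ss:results}
Let $X$ be the space of profiles with $W^\sharp\in C^1(\overline D)$ and $W(|\Omega|)=0$, normed by $\|W^\sharp\|_{C^1}$. For $(W,\psi)\in X\times\cM$, define
\begin{equation}\label{e:theta}
\beta:=-TW_a,\qquad
\theta(W,\psi):=\sup_{0\ne\phi\in H^1_0}\frac{\left|\int\beta\,|Q\phi|^2\right|}{\|\nabla\phi\|^2}.
\end{equation}
We call $(W,\psi)$ an \emph{eddy} if $-\Delta\psi=W(A_\psi)$, and a \emph{stable eddy} if also $\theta<1$. An eddy is a steady Euler flow $\w=f(\psi)$, and $\beta=f'(\psi)$. Our sign condition is
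\begin{equation}\label{e:sign}
\beta\ge\sigma>0.
\end{equation}

Suppose that $\beta$ is bounded and satisfies \eqref{e:sign}. The operator $\beta^{1/2}Q:H_0^1\to L^2$ is compact, and $\theta$ is the square of its norm. Passing to the adjoint, we see that $\theta$ is the maximum of $\int z\cG z\big/\!\int\beta^{-1}z^2$ over nonzero $z$ with $Pz=0$. Thus $\theta<1$ is equivalent to
\begin{equation}\label{e:Arnold}
\int\frac{z^2}\beta>\int z\cG z\qquad\text{for all }0\ne z\in L^2\text{ with }Pz=0.
\end{equation}
This is Arnold's criterion: the second variation of the energy among rearrangements of $\w$ is negative definite.

Under \eqref{e:sign}, we can write $\psi=F'(\w)$ with $F$ convex. The factor $1/\nu$ in \eqref{e:NS} will be eliminated by the nonlinear cancellation
\begin{equation}\label{e:cancel}
\int F'(\w_\nu)\{\w_\nu,\psi_\nu\}=\int\psi_\nu\{\w_\nu,\psi_\nu\}=0.
\end{equation}

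Let $\cH^l$ be the parabolic H\"older space with $l$ derivatives in space and $l/2$ in time. A \emph{stable solution} of \eqref{e:AV} on $[0,\tau_1]$ is a continuous curve $(W,\psi)(\tau)$ of stable eddies such that $W^\sharp$ is a weak solution of \eqref{e:disc} and belongs to $\cH^{1+\alpha}([0,\tau_1]\times\overline D)$ for some $\alpha>0$.

\begin{thm}[Well-posedness for the Streamline-Averaged Equations]\label{thm:wp}
Let $\psi_0\in\cM$ and $\w_0:=-\Delta\psi_0=f_0(\psi_0)$, where $f_0\in C^\infty(\R)$. Assume:
\begin{enumerate}[(i)]
\item (sign condition) $f_0'>0$ on $[0,\max\psi_0]$;
\item (stability condition) Arnold's criterion \eqref{e:Arnold} holds for $\w_0$;
\item (compatibility condition) $f_0(0)=f_0''(0)=0$.
\end{enumerate}
Then there exist $\tau_*\in(0,\infty]$ and a curve $(W,\psi)$ on $[0,\tau_*)$ which, for each $\tau_1<\tau_*$, is the unique stable solution of \eqref{e:AV} on $[0,\tau_1]$ with $\psi(0)=\psi_0$. It is classical, and satisfies \eqref{e:sign} on $[0,\tau_1]$ for some $\sigma>0$. If $\tau_*<\infty$, then either $\sup_{\tau<\tau_*}\theta=1$, or no compact subset of $\cM$ contains all the $\psi(\tau)$.

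If $\tilde\w$ is the vorticity of another such solution on $[0,\tau_1]$, then
\begin{equation}\label{e:stab}
\sup_{[0,\tau_1]}\|\tilde\w-\w\|\le C\|\tilde\w(0)-\w_0\|,
\end{equation}
where $C$ depends only on $\Omega$, $\w_0$ and $\tau_1$.
\end{thm}

\begin{rem}\hfil
\begin{enumerate}[(i)]
\item (Compatibility) Hypothesis (iii) says that $\w_0=\Delta\w_0=0$ on $\partial\Omega$. This is necessary for \eqref{e:NS} to have a solution with datum $\w_0$ that is classical up to $\{0\}\times\partial\Omega$.
\item (Indefinite Forms) We do not require \eqref{e:Arnold} for all $z\in L^2$. That stronger condition means $-\Delta-\beta>0$, and it fails for every strictly convex $f_0$, as one sees by testing with $\psi_0$.
\end{enumerate}
\end{rem}

The next theorem is our principal result.

\begin{thm}[Mathematical Justification on the Time Scale $1/\nu$]\label{thm:just}
Let $(W,\psi)$ be a stable solution on $[0,\tau_1]$ whose datum satisfies the hypotheses of Theorem \ref{thm:wp}. There is a constant $C$ such that, for every $\nu>0$ and every $\w_\nu(0)\in L^2(\Omega)$, the solution of \eqref{e:NS} satisfies
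\begin{equation}\label{e:main}
\sup_{[0,\tau_1]}\|\w_\nu-\w\|^2+\int_0^{\tau_1}\|\nabla(\w_\nu-\w)\|^2\,d\tau
\le C\left(\|\w_\nu(0)-\w_0\|^2+\nu^2\right).
\end{equation}
If $\Delta\w_0$ is nonconstant on some streamline of $\psi_0$, then $\w$ does not solve the heat equation. In this case the rate is optimal: $\sup_{[0,\tau_1]}\|\w_\nu-\w\|\ge c\nu$ for all $\nu\le1$ and all $\w_\nu(0)$.
\end{thm}

\begin{rem}\hfil
\begin{enumerate}[(i)]
\item (Physical Time) Estimate \eqref{e:main} covers $0\le t\le\tau_1/\nu$. The initial perturbation need not be smooth, nor small in terms of $\nu$.
\item (Scope) We make no claim about the no-slip condition, or about flows with hyperbolic stagnation points.
\end{enumerate}
\end{rem}

For the last result, let $\lambda_1<\lambda_2$ be the first two Dirichlet eigenvalues of $\Omega$, and let $e_1>0$ be the first eigenfunction, with $\|\nabla e_1\|=1$.

\begin{thm}[Global-in-Time Validity]\label{thm:global}
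Assume that $e_1\in\cM$. There is $\eta>0$ with the following property. If $\psi_0$ satisfies the hypotheses of Theorem \ref{thm:wp} and $\psi_0/\|\nabla\psi_0\|$ lies within distance $\eta$ of $e_1$ in $C^5(\Ob)$, then $\tau_*=\infty$. If moreover $\w_\nu(0)\to\w_0$ in $L^2$, then
\[
\lim_{\nu\to0}\ \sup_{\tau\ge0}\|\w_\nu(\tau)-\w(\tau)\|=0.
\]
\end{thm}

\begin{rem}[Examples]
If $\partial\Omega$ has positive curvature, then $e_1$ has a single critical point, which is nondegenerate \cite{CC98}. By Hopf's lemma, $e_1\in\cM$. Let $k$ be any smooth function with $k(0)=k''(0)=0$. For small $\e$, the implicit function theorem gives a solution $(\lambda,\psi_0)$ near $(\lambda_1,e_1)$ of
\[
-\Delta\psi_0=\lambda(\psi_0+\e k(\psi_0)),\qquad\psi_0|_{\partial\Omega}=0,\qquad\int(\psi_0-e_1)e_1=0.
\]
All three theorems apply to it, since $\theta$ is continuous and $\theta\le\lambda_1/\lambda_2$ at $e_1$ (Proposition \ref{prop:eddy} and Section \ref{s:global}). If $\Omega$ is not a disc, then $|\nabla e_1|$ is nonconstant on $\partial\Omega$ by \cite{Ser71}. The last assertion of Theorem \ref{thm:just} then applies, for example, to $k(s)=s^3$ and small $\e\ne0$.
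\end{rem}

\section{A Priori Estimates}\label{s:apriori}

This section has three steps. We recover $\psi$ from $W$, we show that stable solutions are regular and keep the sign condition, and we derive the bound used to continue them.

\subsection{Recovering the Stream Function from the Profile}
In an annulus without stagnation points, Choffrut and \v{S}ver\'ak \cite{CS12} parametrized steady flows by their profiles with the Nash--Moser theorem. For stable eddies an iteration of the type used numerically in \cite{ET88} is enough, because $\theta$ is its contraction rate.

\begin{prop}[Stable Eddies with a Given Profile]\label{prop:eddy}
The function $\theta$ is continuous on $X\times\cM$. For each stable eddy $(W_0,\psi_0)$ there are $\delta>0$, $\theta_1<1$, a closed ball $\cU\subset\cM$ centered at $\psi_0$, and a compact set $\cS\subset\cU$, with the following properties for profiles in the ball $\|W-W_0\|_X\le\delta$.
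\begin{enumerate}[(i)]
\item There is exactly one $\psi[W]\in\cU$ such that $(W,\psi[W])$ is an eddy. It lies in $\cS$, and $\theta(W,\psi[W])\le\theta_1$.
\item $\|\psi[W_1]-\psi[W_2]\|_{H^1\cap C^{0,1/3}}\le C\|W_1-W_2\|_{L^2(I)}$.
\item If $W(\tau)$ is continuous in $X$ and continuously differentiable in $C(I)$, then $\psi:=\psi[W]$ is continuously differentiable in $H_0^1\cap C(\Ob)$, and
\begin{equation}\label{e:psitau}
-\Delta\psi_\tau-\beta Q\psi_\tau=W_\tau(A).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Since $|W_a|\le C\|W\|_Xa^{-1/2}$, the function $\beta(A)$ is bounded in $L^{7/4}(\Omega)$, locally uniformly in $(W,\psi)$. By Lemma \ref{lem:area}(i) and Vitali's theorem, it depends continuously on $(W,\psi)$ in $L^{3/2}$. The contractions $P$ on $L^6$ depend strongly continuously on $\psi$, and $H^1_0\subset L^6$ is compact. Hence
\[
\cB_{W,\psi}\phi:=\cG(\beta Q\phi)
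\]
defines a self-adjoint operator on $H^1_0$ that depends continuously on $(W,\psi)$ in the operator norm. Its norm is $\theta$.

Choose $\delta$ and $\cU$ so that $\theta\le\theta_1<1$ and $T\le C$ for $\|W-W_0\|_X\le\delta$ and $\psi\in\cU$. For such pairs $A_\psi$ is uniformly Lipschitz, and $W$ is bounded in $C^{0,1/2}(I)$. By Schauder's estimate,
\[
\Theta_W(\psi):=\cG[W(A_\psi)]\qquad\text{satisfies}\qquad\|\Theta_W(\psi)\|_{C^{2,1/2}}\le R
\]
for a fixed $R$. By interpolation, for small $\e$ the compact convex set
\[
\cS:=\{\psi\in H_0^1;\ \|\psi\|_{C^{2,1/2}}\le R,\ \|\nabla(\psi-\psi_0)\|\le\e\}
\]
is contained in $\cU$.

Let $\psi^0,\psi^1\in\cU$ and $\psi^s:=(1-s)\psi^0+s\psi^1$. The points $x_{\psi^s}$ form a $C^1$ curve, which is a null set. Outside this curve, Lemma \ref{lem:area}(ii) gives
\begin{equation}\label{e:segment}
W(A_{\psi^1})-W(A_{\psi^0})=\int_0^1\beta^sQ^s(\psi^1-\psi^0)\,ds,
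\end{equation}
where $\beta^s$ and $Q^s$ correspond to $(W,\psi^s)$. Consequently,
\[
\|\nabla(\Theta_{W_1}(\psi^1)-\Theta_{W_2}(\psi^0))\|\le\theta_1\|\nabla(\psi^1-\psi^0)\|+C\|W_1-W_2\|_{L^2(I)}.
\]
Since $\Theta_{W_0}(\psi_0)=\psi_0$, after reducing $\delta$ the map $\Theta_W$ is a contraction of $\cS$ into itself. This proves (i) and the $H^1$ bound in (ii). The right side of \eqref{e:segment} is bounded in $L^{6/5}$ by $C\|\nabla(\psi^1-\psi^0)\|$. Hence (ii) holds in the Sobolev space $\mathsf W^{2,6/5}\subset C^{0,1/3}$.

In (iii), the difference quotients of $\psi$ are therefore bounded in $\mathsf W^{2,6/5}$, and precompact in $H_0^1\cap C(\Ob)$. Also, $\psi(\tau)$ is continuous in $\cM$ because $\cS$ is compact. By \eqref{e:segment}, every limit of the quotients equals $(1-\cB_{W,\psi})^{-1}\cG[W_\tau(A)]$. This expression is continuous in $H^1_0$ and locally bounded in $\mathsf W^{2,6/5}$, so it is continuous in $C(\Ob)$.
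\end{proof}

\begin{lem}[H\"older Continuity of the Diffusivity]\label{lem:kappa}
Let $(W,\psi)(\tau)$ be eddies, with $\psi(\tau)$ in a compact set $\cN\subset\cM$. Assume that $W^\sharp$ and $\psi$ are H\"older continuous in time and space. Then $\psi$ is bounded in some $C^{2,\alpha}(\Ob)$, and $T^\sharp$ and $\kappa^\sharp$ are H\"older continuous in time and space. The exponents and bounds depend only on $\cN$ and on those assumed.
\end{lem}

\begin{proof}
The function $W(A)$ is H\"older continuous in $x$, so $\psi$ is bounded in $C^{2,\alpha}$. By Lemma \ref{lem:transfer}, $T^\sharp$ is bounded in $C^{0,\alpha}$. Thus $\Psi$ is bounded in $C^{1,\alpha/2}(I)$. By Lemma \ref{lem:area}(ii), $\Psi$ is H\"older continuous in $\tau$ in the supremum norm. By interpolation, so is $\Psi_a=-1/T$. The claim for $\kappa^\sharp$ follows from \eqref{e:disc}.
\end{proof}

\subsection{Regularity and Propagation of the Sign Condition}
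From now on, (P1)--(P4) are the linear parabolic results listed in Appendix \ref{app:parabolic}.

\begin{prop}[Regularity]\label{prop:reg}
Let $(W,\psi)$ be a stable solution on $[0,\tau_1]$ whose datum satisfies the hypotheses of Theorem \ref{thm:wp}. Then \eqref{e:psitau} holds, \eqref{e:sign} holds for some $\sigma>0$, and
\begin{equation}\label{e:reg}
\begin{aligned}
\psi&\in C([0,\tau_1];C^4(\Ob))\cap C^1([0,\tau_1];C^2(\Ob))\cap H^2(0,\tau_1;H^1_0),\\
W,\Psi&\in C([0,\tau_1];C^3(I))\cap C^1([0,\tau_1];C^1(I))\cap H^1(0,\tau_1;H^2(I)).
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
By elliptic regularity and Lemma \ref{lem:transfer}, $\psi_0$ and $W^\sharp(0)=\av{\w_0}^\sharp$ are smooth. Near each time we have $\psi=\psi[W]$ by Proposition \ref{prop:eddy}. Hence $\psi$ is H\"older continuous in $\tau$, and Lemma \ref{lem:kappa} applies.

\emph{Step 1: space derivatives.} Write $\cC^m$ for the functions whose space derivatives of order at most $m$ are H\"older continuous in time and space, with some exponent, on the closed cylinder. Write $\cC^m_\loc$ if this holds on the product of $[0,\tau_1]$ with every compact subset of the open domain. By interpolation, a function in $\cC^0$ which is bounded in $C^{m,\alpha}$ belongs to $\cC^m$. Lemma \ref{lem:transfer}, the elliptic Schauder estimates and induction on $m$ give
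\begin{equation}\label{e:chain}
W^\sharp\in\cC^m\quad\Longrightarrow\quad\psi\in\cC^{m+2}\quad\text{and}\quad T^\sharp,\kappa^\sharp\in\cC^m,
\end{equation}
and likewise for $\cC^m_\loc$. In particular, $\kappa^\sharp\in\cC^1$.

By \eqref{e:avLap}, $\dv(\kappa^\sharp\nabla W^\sharp)=\av{\Delta\w_0}^\sharp$ at $\tau=0$, and this vanishes on $\partial D$. So (P3) gives $W^\sharp\in\cC^2$ and $W^\sharp_\tau\in\cC^0$. Then $\psi\in\cC^4$ and $T^\sharp,\kappa^\sharp\in\cC^2$.

Suppose that $W^\sharp\in\cC^m_\loc$. By \eqref{e:chain}, each derivative $U$ of $W^\sharp$ of order $m-1$ solves $U_\tau=\dv(\kappa^\sharp\nabla U)+S$ with $S\in\cC^0_\loc$. The local form of (P3) gives $W^\sharp\in\cC^{m+1}_\loc$. Therefore $W^\sharp$, $W^\sharp_\tau$, $T^\sharp$ and $\psi$ lie in $\cC_\loc^m$ for all $m$.

With $r=|y|$ we have $\partial_a=(2\pi r)^{-1}\partial_r$, and $r^{-1}U'(r)=\int_0^1U''(sr)\,ds$ for even $U$. Thus $W$, $W_\tau$ and $T$ have continuous $a$-derivatives of all orders for $0\le a<|\Omega|$. Near $a=|\Omega|$, regularity in $a$ and in $y$ are equivalent.

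\emph{Step 2: one time derivative.} Proposition \ref{prop:eddy} now gives \eqref{e:psitau}, with $\psi_\tau$ bounded in $C^{0,1/3}$. By Lemma \ref{lem:transfer}, $Q\psi_\tau$ is H\"older continuous in $x$. Hence $\psi_\tau$ is bounded in some $C^{2,\alpha}(\Ob)$ and, by iteration, in $C^m_\loc(\Omega)$ for all $m$. It follows that $\Psi_\tau=\av{\psi_\tau}$ is bounded in $C^{2,\alpha}(I)$. By interpolation, $\psi_\tau$ and $\Psi_\tau$ are continuous in $\tau$ with values in $C^2$. Thus $T_\tau=T^2\Psi_{a\tau}$ and $\kappa_\tau$ belong to $C([0,\tau_1];C^1(I))$.

The function $Z:=W^\sharp_\tau$ is continuous, vanishes on $\partial D$, has a smooth initial value, and solves
\[
Z_\tau=\dv(\kappa^\sharp\nabla Z)+\dv(\kappa^\sharp_\tau\nabla W^\sharp)\qquad\text{in }D.
\]
The last term is bounded. By the maximum principle, $Z$ is the solution given by (P4). So $W_{a\tau}$ is continuous, and $W_{\tau\tau}$ and $W_{aa\tau}$ are square integrable. The equation $KW_{aa}=W_\tau-K_aW_a$ shows that $W_{aaa}$ is continuous up to $a=|\Omega|$. This proves the second line of \eqref{e:reg}.

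\emph{Step 3: two time derivatives.} Since $\Psi(\tau,A)=\psi$, the function $A$ is $C^1$ in $(\tau,x)$. For fixed $\tau$, let $\cR_s(\tau,x)$ be the point reached from $x$ by following the field $(\partial_2\psi,-\partial_1\psi)$ for the time $sT(\tau,A(\tau,x))$. The map $\cR$ is $C^1$ in $(s,\tau,x)$. Each $\cR_s$ preserves the streamlines and the measure $dl/|\nabla\psi|$ on them, so it preserves area. Moreover,
\begin{equation}\label{e:rot}
\cR_0=\cR_1=\mathrm{Id},\qquad P\phi=\int_0^1\phi\circ\cR_s\,ds.
\end{equation}
Thus $\beta Q:C^1(\Ob)\to L^\infty$ is Lipschitz in $\tau$. We subtract \eqref{e:psitau} at two times and use $\max\theta<1$, to obtain
\[
\|\nabla(\psi_\tau(\tau')-\psi_\tau(\tau))\|\le C\|W_\tau(\tau')-W_\tau(\tau)\|_{L^2(I)}+C|\tau'-\tau|.
\]
Since $W_{\tau\tau}\in L^2$, this completes the proof of \eqref{e:reg}.

\emph{Step 4: the sign condition.} The flux $J:=-KW_a=4\pi a\kappa\beta/T$ satisfies $J_a=-W_\tau$. Hence, classically up to the boundary,
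\[
J_\tau=KJ_{aa}+\frac{\kappa_\tau}\kappa J,\qquad J|_{a=0}=0,\qquad J_a|_{a=|\Omega|}=0,\qquad J|_{\tau=0}\ge ca.
\]
For small $\e>0$ and large $\mu>\sup|\kappa_\tau/\kappa|$, the function $j:=\e e^{-\mu\tau}\sin\frac{\pi a}{2|\Omega|}$ is a subsolution with the same boundary conditions, and $j\le J$ at $\tau=0$. At a negative minimum of $e^{-\mu\tau}(J-j)$ we would have $\tau>0$ and $a>0$. The $\tau$-derivative there would be nonpositive and the second $a$-derivative nonnegative, also if $a=|\Omega|$. This contradicts the equation. So $J\ge j\ge ca$, which gives \eqref{e:sign}.
\end{proof}

\subsection{Uniform H\"older Estimates}
The next estimate shows that the solution cannot lose regularity while its streamlines and its stability are under control.

\begin{prop}[A Priori Estimates]\label{prop:unif}
Let $(W,\psi)$ be as in Proposition \ref{prop:reg}, and let $0\le\tau_0<\tau_1\le\tau_0+1$. Assume that on $[\tau_0,\tau_1]$ we have $\theta\le\theta_1<1$, and that $\psi$ stays in a compact set $\cN\subset\cM$. Then on this interval
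\[
\|W^\sharp\|_{\cH^{1+\gamma}}+\sup_\tau\|\psi\|_{C^{2,\gamma}}+\int_{\tau_0}^{\tau_1}\|\nabla\psi_\tau\|^2\,d\tau\le C,
\]
where $\gamma>0$ and $C$ depend only on $\cN$, $\theta_1$ and a bound for $\|W^\sharp(\tau_0)\|_{C^2}$. For the norms over $\tau\ge\tau_0+\frac12$, they depend only on $\cN$ and $\theta_1$.
\end{prop}

\begin{proof}
Since $\psi\in\cN$, we have $|W|\le C$ and $1\le\kappa\le C$. Multiplying \eqref{e:AV} by $W$ gives $\int_{\tau_0}^{\tau_1}\int_IKW_a^2\,da\,d\tau\le C$. Multiplying \eqref{e:psitau} by $\psi_\tau$ and using Lemma \ref{lem:area}(iii), we get
\begin{align*}
(1-\theta_1)\|\nabla\psi_\tau\|^2&\le\int_IW_\tau\av{\psi_\tau}\,da=-\int_IKW_a\,\partial_a\av{\psi_\tau}\,da\\
&\le C\Big(\int_IKW_a^2\,da\Big)^{1/2}\|\nabla\psi_\tau\|.
\end{align*}
This bounds $\psi_\tau$ in $L^2(\tau_0,\tau_1;H^1_0)$. As $\psi$ is bounded in $C^2$, it is H\"older continuous in time and space. So is $W^\sharp$, by (P1). Lemma \ref{lem:kappa} and (P2) give the remaining bounds. For the last assertion, use (P1) for $\tau\ge\tau_0+\frac14$, and then (P2) for $\tau\ge\tau_0+\frac12$.
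\end{proof}

\section{Existence}\label{s:exist}

Here we construct a local solution by a fixed point argument, and then continue it.

\begin{prop}[Local Existence]\label{prop:local}
Every stable eddy $(W_0,\psi_0)$ with $W_0^\sharp\in C^{1,\alpha}(\overline D)$, $\alpha>0$, is the initial value of a stable solution on some interval $[0,\tau_1]$.
\end{prop}

\begin{proof}
Take $\delta$ from Proposition \ref{prop:eddy}. For $\tau_1\le1$, consider the closed convex set of all $W\in C([0,\tau_1];X)$ such that
\begin{equation}\label{e:set}
\|W(\tau)-W_0\|_X\le\delta,\qquad\|W(\tau)-W(\tau')\|_{L^\infty}\le|\tau-\tau'|^{1/2}.
\end{equation}
For such $W$, let $\kappa\ge1$ be the diffusivity of the eddies $(W,\psi[W])$. By Proposition \ref{prop:eddy} and Lemma \ref{lem:kappa}, $\|\kappa^\sharp\|_{\cH^\gamma}\le C$, with $\gamma\in(0,\alpha]$ and $C$ independent of $W$ and $\tau_1$. Solve
\[
U_\tau=\dv(\kappa^\sharp\nabla U),\qquad U|_{\partial D}=0,\qquad U(0)=W_0^\sharp.
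\]
By uniqueness $U$ is radial, say $U=\widetilde W^\sharp$. By (P2), $\|U\|_{\cH^{1+\gamma}}\le C$. In particular,
\[
\|\widetilde W(\tau)-W_0\|_X\le C\tau^{\gamma/2},\qquad\|\widetilde W(\tau)-\widetilde W(\tau')\|_{L^\infty}\le C|\tau-\tau'|^{(1+\gamma)/2}.
\]
For small $\tau_1$, the map $W\mapsto\widetilde W$ therefore sends the set \eqref{e:set} into a compact subset of itself. If $W_n\to W$, then $\kappa_n\to\kappa$ uniformly, so $\widetilde W_n\to\widetilde W$ by compactness and linear uniqueness. Schauder's theorem gives a fixed point $W$, and $(W,\psi[W])$ is a stable solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
We use Theorem \ref{thm:just}, whose proof relies only on Proposition \ref{prop:reg}. Let $\w$ and $\tilde\w$ come from two stable solutions, and solve \eqref{e:NS} with $\w_\nu(0)=\tilde\w(0)$. Applying \eqref{e:main} to both and letting $\nu\to0$, we get \eqref{e:stab}. This also proves uniqueness, since $\psi=\cG\w$ and $W=\av\w$.

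By Proposition \ref{prop:local} there is a maximal solution, defined on $[0,\tau_*)$. Proposition \ref{prop:reg} gives its regularity and the sign condition. Suppose that $\tau_*<\infty$ and that both alternatives in the theorem fail. By Proposition \ref{prop:unif}, $(W,\psi)(\tau)$ converges in $X\times\cM$ as $\tau\to\tau_*$, and $W^\sharp$ is of class $\cH^{1+\gamma}$ up to $\tau_*$. The limit is a stable eddy, because $\theta$ is continuous. Proposition \ref{prop:local} then extends the solution beyond $\tau_*$, a contradiction.
\end{proof}

\section{Mathematical Justification of the Formal Derivation}\label{s:just}

We now prove Theorem \ref{thm:just} by the entropy method. Three lemmas are stated first, and are proved at the end of the section. Primes denote derivatives in the vorticity variable $\xi$. The first lemma is the counterpart of the convex function in \cite{Bre03} and \cite[Section 5]{SW15}.

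\begin{lem}[Convex Function]\label{lem:F}
There is $F:[0,\tau_1]\times\R\to\R$ such that $F(\tau,0)=F'(\tau,0)=0$, $c\le F''\le C$, the derivatives $F'''$, $F''''$ and $F''_\tau$ are bounded and continuous, and
\begin{equation}\label{e:F}
F'(\tau,\w)=\psi,\qquad F''(\tau,\w)=1/\beta.
\end{equation}
\end{lem}

\begin{lem}[Corrector]\label{lem:chi}
Let $h:=\Delta\w-\w_\tau$. Then $Ph=0$ and
\begin{equation}\label{e:h}
h=Q\Delta\w-\beta Q\psi_\tau.
\end{equation}
There is $\chi\in C([0,\tau_1];C^1(\Ob))\cap H^1(0,\tau_1;L^2)$ with $\chi|_{\partial\Omega}=0$ and $\{\chi,\w\}=h$.
\end{lem}

Fix functions $\Phi_j\in C_c^\infty(0,\infty)$, $j\ge1$, whose derivatives are dense in $L^2(0,M)$ for every $M>0$. For $w\in L^2$, define
\begin{align*}
L(\tau,w)&:=\int\{F(\tau,\w+w)-F(\tau,\w)-\psi w\}-\frac12\int w\cG w,\\
N_j(\tau,w)&:=\int\{\Phi_j(\w+w)-\Phi_j(\w)\}.
\end{align*}

\begin{lem}[Coercivity]\label{lem:coercive}
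There is an integer $n\ge1$ such that, for $\tau\in[0,\tau_1]$ and $\|w\|\le1/n$,
\[
L(\tau,w)+n\sum_{j\le n}N_j(\tau,w)^2\ge\frac1n\|w\|^2.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:just}]
Put $w:=\w_\nu-\w$ and $\phi:=\cG w$. Let $\cL:=\beta^{-1}-\cG$, which is symmetric on $L^2$. We omit the argument $\tau$ of $F$.

\emph{Step 1: balance laws.} Let $\Phi(\tau,\xi)$ be $F$, one of the $\Phi_j$, or $\xi^2$. In each case $\Phi'(\tau,0)=0$. For both $v=\w_\nu$ and $v=\w$,
\begin{equation}\label{e:balance}
\frac d{d\tau}\int\Phi(v)=\int\{\Phi_\tau(v)-\Phi''(v)|\nabla v|^2\},\qquad
\frac12\frac d{d\tau}\int v\cG v=-\|v\|^2.
\end{equation}
For $\w_\nu$, this follows from the cancellation \eqref{e:cancel}, which holds with any $\Phi$ in place of $F$. For $\w$, it follows from $Ph=0$, because $\Phi'(\w)$ and $\psi$ are constant on streamlines.

\emph{Step 2: the entropy.} Note that $L$ is the difference of the values of $\int F(v)-\frac12\int v\cG v$ at $v=\w_\nu$ and $v=\w$. Therefore
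\[
\frac{dL}{d\tau}=\int\{F_\tau(\w_\nu)-F_\tau(\w)\}-\int\{F''(\w_\nu)|\nabla\w_\nu|^2-F''(\w)|\nabla\w|^2\}+\int(2\w w+w^2).
\]
The first integrand is $F'_\tau(\w)w+O(w^2)$. Since $F''(\w)\nabla\w=\nabla\psi$, the second is
\[
F''(\w_\nu)|\nabla w|^2+2\nabla\psi\cdot\nabla w+F'''(\w)|\nabla\w|^2w+O(|w||\nabla w|+w^2).
\]
Moreover, $\int\nabla\psi\cdot\nabla w=\int\w w$. To identify the remaining linear terms, apply $\partial_\tau-\Delta$ to $\psi=F'(\tau,\w)$. The left side gives $-\cG h$, because $\cG\Delta\w=-\w=\Delta\psi$. We obtain the key identity
\begin{equation}\label{e:key}
F'_\tau(\w)-F'''(\w)|\nabla\w|^2=\cL h.
\end{equation}
By Young's inequality, it follows that
\begin{equation}\label{e:dL}
\frac{dL}{d\tau}\le-c\|\nabla w\|^2+C\|w\|^2+\int h\,\cL w.
\end{equation}

\emph{Step 3: the linear term.} We have $\{w,\psi\}+\{\w,\phi\}=\{\cL w,\w\}$. Hence \eqref{e:NS} can be written as
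\begin{equation}\label{e:w}
\nu(w_\tau-\Delta w-h)+\{\cL w,\w\}+\{w,\phi\}=0.
\end{equation}
Multiply by $\chi$ and integrate. Since $\chi$ vanishes on $\partial\Omega$ and $h=\{\chi,\w\}$,
\[
\int\chi\{\cL w,\w\}=-\int h\,\cL w,\qquad\int\chi h=0,\qquad\int\chi\{w,\phi\}=\int w\{\phi,\chi\}.
\]
Therefore
\begin{equation}\label{e:linear}
\int h\,\cL w=\nu\frac d{d\tau}\int\chi w-\nu\int\chi_\tau w+\nu\int\nabla\chi\cdot\nabla w+\int w\{\phi,\chi\}.
\end{equation}
The last integral is at most $C\|w\|^2$. No negative power of $\nu$ appears.

\emph{Step 4: closing the estimate.} We have $|N_j|\le C\|w\|$ for $j\le n$. By \eqref{e:balance},
\begin{equation}\label{e:dN}
\left|\frac d{d\tau}N_j^2\right|\le C\|w\|\left(\|\nabla w\|^2+\|\nabla w\|+\|w\|\right).
\end{equation}
For a large constant $C_1$, define
\[
\cE:=L+n\sum_{j\le n}N_j^2-\nu\int\chi w+C_1\nu^2.
\]
By Lemma \ref{lem:coercive}, $\cE$ is comparable to $\|w\|^2+\nu^2$ while $\|w\|\le1/n$. By \eqref{e:dL}, \eqref{e:linear} and \eqref{e:dN}, there is $\delta_0\in(0,1/n]$ such that, while $\|w\|\le\delta_0$,
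\[
\frac{d\cE}{d\tau}+c\|\nabla w\|^2\le C\cE+C\nu^2\|\chi_\tau\|^2.
\]
Gr\"onwall's inequality and continuous induction give \eqref{e:main} when $\|w(0)\|+\nu$ is below a fixed positive number. Otherwise, \eqref{e:balance} with $\Phi=\xi^2$ bounds the left side of \eqref{e:main} by $C(1+\|w(0)\|^2)$, which suffices.

\emph{Step 5: optimality.} If $h(0)=0$, then $\psi_\tau(0)=-\w_0$, so $Q\psi_\tau(0)=0$. Then \eqref{e:h} gives $Q\Delta\w_0=0$. Under the last hypothesis of the theorem we thus have $h\not\equiv0$, and $\w$ does not solve the heat equation. Choose $\zeta\in C_c^\infty((0,\tau_1)\times\Omega)$ with $\int_0^{\tau_1}\!\int h\zeta=1$. Test \eqref{e:w} with $\zeta$, and move the derivatives off $w$ as in Step 3. For $\nu\le1$ this gives $\nu\le C(m+m^2)$, where $m:=\sup\|w\|$. Hence $m\ge c\nu$.
\end{proof}

It remains to prove the three lemmas.

\begin{proof}[Proof of Lemma \ref{lem:F}]
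By \eqref{e:sign}, $W(\tau,\cdot)$ is a diffeomorphism from $I$ onto $[0,M(\tau)]$, where $M:=W(\tau,0)$. Define $\ell$ on $[0,\tau_1]\times[0,1]$ by
\[
\ell\big(\tau,W(\tau,a)/M(\tau)\big):=-\log\beta(\tau,a).
\]
Since $\beta=W_a/\Psi_a$, \eqref{e:reg} gives $\ell\in C([0,\tau_1];C^2)\cap C^1([0,\tau_1];C^0)$. Extend $\ell(\tau,\cdot)$ to $\R$, with support in $[-1,2]$, by a fixed linear extension operator which is bounded on $C^0$ and on $C^2$. Put $F''(\tau,\xi):=\exp\ell(\tau,\xi/M(\tau))$, and integrate twice from $\xi=0$. The stated bounds follow. Finally, $F'(\tau,W)$ and $\Psi$ have the same $a$-derivative and vanish at $a=|\Omega|$, which gives \eqref{e:F}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:chi}]
Lemma \ref{lem:area}(ii) gives $\w_\tau=W_\tau(A)+\beta Q\psi_\tau$. By \eqref{e:avLap} and \eqref{e:AV}, $P\Delta\w=W_\tau(A)$. This proves $Ph=0$ and \eqref{e:h}. Next,
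\[
\Delta\w=\dv(\beta\nabla\psi)=-T\beta_a|\nabla\psi|^2-\beta\w,
\]
so that
\[
h=\beta QH,\qquad H:=-\frac{T\beta_a}\beta|\nabla\psi|^2-\psi_\tau.
\]
At $a=|\Omega|$ we have $0=W_\tau=\av{\Delta\w}=-T\beta_a\av{|\nabla\psi|^2}$. Hence $\beta_a=0$ there, and $H=0$ on $\partial\Omega$. By \eqref{e:reg}, $H\in C([0,\tau_1];C^1(\Ob))\cap H^1(0,\tau_1;L^2)$.

We now use the usual formula for inverting a periodic vector field:
\[
\chi:=T(A)\int_0^1\left(s-\tfrac12\right)H\circ\cR_s\,ds.
\]
The maps $\cR_s$ are $C^1$ in $(s,\tau,x)$, and they preserve area and $\partial\Omega$. So $\chi$ has the same regularity and boundary values as $H$. By \eqref{e:rot},
\[
\{\chi,\psi\}=\int_0^1\left(s-\tfrac12\right)\partial_s(H\circ\cR_s)\,ds=QH.
\]
Thus $\{\chi,\w\}=\beta\{\chi,\psi\}=h$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:coercive}]
Suppose that for every $n$ the inequality fails at some $(s_n,w_n)$ with $\e_n:=\|w_n\|\in(0,1/n]$. Along a subsequence, $s_n\to\tau$ and $z_n:=w_n/\e_n\rightharpoonup z$ in $L^2$. By Taylor's formula,
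\[
\frac{2L(s_n,w_n)}{\e_n^2}=\int b_nz_n^2-\int z_n\cG z_n,\qquad
b_n:=2\int_0^1(1-s)F''(s_n,\w(s_n)+sw_n)\,ds.
\]
Here $c\le b_n\le C$, and $b_n\to1/\beta(\tau)$ in measure. Hence $b_n^{1/2}z_n\rightharpoonup\beta^{-1/2}z$. Since $\cG$ is compact and $L(s_n,w_n)<\e_n^2/n$,
\[
\max\Big\{c,\int\frac{z^2}\beta\Big\}\le\liminf\int b_nz_n^2\le\int z\cG z.
\]
In particular, $z\ne0$.

On the other hand, $L(s_n,w_n)\ge-C\e_n^2$. This forces $N_j(s_n,w_n)/\e_n\to0$ for each $j$. The limit of this quotient is $\int\Phi_j'(\w)z=\int_I\Phi_j'(W)\av z\,da$. As $W(\tau,\cdot)$ is a diffeomorphism, the density of the $\Phi_j'$ gives $Pz=0$. This contradicts \eqref{e:Arnold} at the time $\tau$.
\end{proof}

\section{Global-in-Time Solutions}\label{s:global}

Theorem \ref{thm:global} follows from Proposition \ref{prop:unif} and the monotonicity of the Dirichlet quotient. This quotient is a classical tool for the Navier--Stokes equations \cite{FS84}.

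\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $(W_*,e_1)$ be the eddy with vorticity $\lambda_1e_1$. For it, $\beta=\lambda_1$ and $Qe_1=0$. Hence $\|Q\phi\|^2\le\lambda_2^{-1}\|\nabla\phi\|^2$, and $\theta\le\lambda_1/\lambda_2<1$. Apply Proposition \ref{prop:eddy} at this eddy, and let
\[
\cV:=\{\|W-W_*\|_X\le\delta\}\times\cU.
\]
Multiplying $(W,\psi)$ by a positive constant preserves $\kappa$, $\theta$ and \eqref{e:AV}. Put $(\widehat W,\hat\psi):=(W,\psi)/\|\nabla\psi\|$ and $\Lambda:=\|\w\|^2/\|\nabla\psi\|^2$. By \eqref{e:balance} and $\|\w\|^2=\int\nabla\w\cdot\nabla\psi$,
\[
\frac d{d\tau}\log\|\nabla\psi\|=-\Lambda,\qquad
\frac{d\Lambda}{d\tau}=2\,\frac{\|\w\|^4-\|\nabla\w\|^2\|\nabla\psi\|^2}{\|\nabla\psi\|^4}\le0.
\]
Thus $\lambda_1\le\Lambda\le\lambda_1+C\eta$. Expanding $\hat\psi>0$ in eigenfunctions, we find
\begin{equation}\label{e:close}
\|\nabla(\hat\psi-e_1)\|\le C\eta^{1/2}\qquad\text{on }[0,\tau_*).
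\end{equation}

By Lemma \ref{lem:transfer}, $\widehat W^\sharp(0)$ is bounded in $C^2$, uniformly for small $\eta$. By Lemma \ref{lem:area}(i) and interpolation, $(\widehat W,\hat\psi)(0)$ lies in the interior of $\cV$ if $\eta$ is small. Suppose that $(\widehat W,\hat\psi)\in\cV$ on $[0,\tau_2]$. There $\hat\psi\in\cS$ and $\theta\le\theta_1$. For $0<\tau\le\tau_2$, let $\tau_0:=\max\{0,\tau-1\}$. On $[\tau_0,\tau]$, the function $\psi/\|\nabla\psi(\tau_0)\|$ stays in the fixed compact set
\[
\{s\phi;\ e^{-\lambda_1-1}\le s\le1,\ \phi\in\cS\}\subset\cM.
\]
Proposition \ref{prop:unif} bounds $(\widehat W^\sharp,\hat\psi)(\tau)$ in $C^{1,\gamma}\times C^{2,\gamma}$, independently of $\tau$, $\tau_2$ and $\eta$.

By \eqref{e:close} and interpolation, $\hat\psi\to e_1$ in $C^2$ as $\eta\to0$, uniformly in $\tau$ and $\tau_2$. Hence $\widehat W=\av{-\Delta\hat\psi}\to W_*$ in $C(I)$, and then in $X$. For small $\eta$, the pair $(\widehat W,\hat\psi)$ therefore never reaches the boundary of $\cV$. Neither alternative of Theorem \ref{thm:wp} can occur at a finite time, so $\tau_*=\infty$.

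Finally, \eqref{e:balance} gives $\|\w_\nu(\tau)\|+\|\w(\tau)\|\le Ce^{-\lambda_1\tau}$. We use this bound for $\tau\ge\tau_1$, and \eqref{e:main} on $[0,\tau_1]$. Letting $\nu\to0$ and then $\tau_1\to\infty$ finishes the proof.
\end{proof}

\appendix

\section{Properties of the Area Variable}\label{app:area}

This appendix proves the facts about $A$, $T$ and $\av\cdot$ that were used above. Throughout, $\cN$ is a compact subset of $\cM$.

\begin{lem}[Calculus Facts]\label{lem:area}\hfil
\begin{enumerate}[(i)]
\item $T$ and $\av\phi$ extend continuously to $a=0$. The functions $A$, $T$ and $\av\phi$ depend continuously on $(\psi,\phi)\in\cM\times C(\Ob)$ in the supremum norm. For $\psi\in\cN$, both $T$ and $|\nabla\psi|^2/A$ lie between positive constants.
\item We have $\|\Psi_1-\Psi_2\|_{L^\infty}\le\|\psi_1-\psi_2\|_{L^\infty}$. If a curve $\psi^s$ in $\cM$ has the derivative $\phi$ in $C(\Ob)$, then
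\[
\partial_s\Psi=\av\phi\quad\text{for }0<a<|\Omega|,\qquad\partial_sA=-TQ\phi\quad\text{in }\Omega\setminus\{x_\psi\}.
\]
\item For $\psi\in\cN$ and $\phi\in C^1(\Ob)$, we have $\int_Ia|\partial_a\av\phi|^2\,da\le C\|\nabla\phi\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Away from $x_\psi$, use $\psi$ as a coordinate. In polar coordinates $(\rho,\vartheta)$ around $x_\psi$, the quotient $-\partial_\rho\psi/\rho$ is an average of $-\partial_\rho^2\psi$ along a segment. For small $\rho\ge0$ it is therefore positive and jointly continuous in $(\psi,\rho,\vartheta)$. So the small streamlines are star-shaped, $dl/|\nabla\psi|=\rho\,d\vartheta/|\partial_\rho\psi|$ on them, and both $A$ and $|\nabla\psi|^2$ are comparable to $\rho^2$. The claims follow.

(ii) The first claim holds because $\Psi$ is the decreasing rearrangement of $\psi$. Let $0<b<\max\psi$, let $\phi_\e\to\phi$ uniformly, and let $d_\e\to d$. Using $\psi$ as a coordinate near $\{\psi=b\}$, we have
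\[
|\{\psi+\e\phi_\e>b+\e d_\e\}|=|\{\psi>b\}|+\e\oint_{\psi=b}\frac{\phi-d}{|\nabla\psi|}\,dl+o(\e).
\]
The choice $b=\psi(x)$, $d_\e=\phi_\e(x)$ gives the formula for $\partial_sA$. Next take $b=\Psi(a)$, and let $d_\e$ be the difference quotients of $\Psi(a)$. They are bounded, and the left side equals $a$. So each of their limits is $\av\phi(a)$.

(iii) For a constant $d$, the quantity $T(\av\phi-d)$ is the outward flux of the field $-(\phi-d)\nabla\psi/|\nabla\psi|^2$ through $\{A=a\}$. Differentiate in $a$, and then take $d=\av\phi(a)$:
\[
T\,\partial_a\av\phi=-\Big\langle\dv\frac{(\phi-d)\nabla\psi}{|\nabla\psi|^2}\Big\rangle.
\]
On this streamline, $|\phi-d|\le\oint|\nabla\phi|\,dl\le Ca^{1/2}\av{|\nabla\phi|}$. By (i), we get $|\partial_a\av\phi|\le Ca^{-1/2}\av{|\nabla\phi|}$. Jensen's inequality and \eqref{e:coarea} conclude the proof.
\end{proof}

\begin{lem}[Transfer of Regularity]\label{lem:transfer}
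Let $k\ge2$, $0<\alpha<1$ and $\psi\in\cN\cap C^{k,\alpha}(\Ob)$.
\begin{enumerate}[(i)]
\item $T^\sharp\in C^{k-2,\alpha}(\overline D)$. If $\phi\in C^{j,\alpha}(\Ob)$ with $j\le k-2$, then $\av\phi^\sharp\in C^{j,\alpha}(\overline D)$.
\item If $U^\sharp\in C^{j,\alpha}(\overline D)$ with $j\le k-1$, then $U(A)\in C^{j,\alpha}(\Ob)$.
\end{enumerate}
The bounds depend only on $\cN$ and on the norms in the hypotheses. The same statements hold for the local H\"older spaces on $\Omega$ and $D$.
\end{lem}

\begin{proof}
Away from $x_\psi$, the claims follow by using $\psi$ as a coordinate. We work near $x_\psi=0$, and first prove a Morse lemma that loses only one derivative.

Let $p$ be the Taylor polynomial of degree $k$ of $\psi(0)-\psi$, and let $B(x):=\int_0^1(1-s)\nabla^2p(sx)\,ds$. In the smooth coordinates $q:=B(x)^{1/2}x$,
\[
\psi(0)-\psi=|q|^2+E(q),\qquad|\nabla^iE|\le C|q|^{k+\alpha-i}\quad\text{for }i\le k.
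\]
Put $z:=q(1+E/|q|^2)^{1/2}$. Then $|\nabla^i(z-q)|\le C|q|^{k-1+\alpha-i}$ for $i\le k$ and $q\neq0$. Hence $z$ is a $C^{k-1,\alpha}$ chart, and $\psi=\psi(0)-|z|^2$.

Let $g:=|\det(\partial x/\partial z)|\in C^{k-2,\alpha}$. Denote the average over rotations of $z$ by a bar; this operation preserves H\"older spaces. Then
\[
T=\pi\bar g,\qquad T\av\phi=\pi\,\overline{g\phi},\qquad A=\pi|z|^2\mu(z),\qquad\mu(z):=\int_0^12s\,\bar g(sz)\,ds.
\]
The radial field $z\mu$ is a gradient, and its divergence is $2\bar g$. By Schauder's estimate, $z\mu\in C^{k-1,\alpha}$. Hence $z\otimes\nabla\mu=\nabla(z\mu)-\mu\,\mathrm{Id}$ belongs to $C^{k-2,\alpha}$, and it vanishes at $0$. It follows that $y:=z\mu^{1/2}$ is again a $C^{k-1,\alpha}$ chart. In this chart $A=\pi|y|^2$, so $U(A)=U^\sharp(y)$ for every $U$. This proves (ii), and the formulas for $T$ and $T\av\phi$ prove (i).
\end{proof}

\section{Linear Parabolic Equations}\label{app:parabolic}

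We list the results from \cite[Chapters III--IV]{LSU68} and \cite[Chapters IV--VII]{Lie96} that we use. Let $1\le k\le C$ on $[0,\tau_1]\times\overline D$, and let $U$ be the weak solution of
\[
U_\tau=\dv(k\nabla U)+S,\qquad U|_{\partial D}=0,\qquad U(0)=U_0,
\]
where $U_0=0$ on $\partial D$. Let $0<\alpha<1$.
\begin{enumerate}
\item[(P1)] If $S=0$ and $U_0\in C^1$, then $U$ is H\"older continuous on the closed cylinder.
\item[(P2)] If $S=0$, $k\in\cH^\alpha$ and $U_0\in C^{1,\alpha}$, then $U\in\cH^{1+\alpha}$.
\item[(P3)] If $k,\nabla k,S\in\cH^\alpha$, $U_0$ is smooth, and $\dv(k\nabla U_0)+S=0$ on $\{0\}\times\partial D$, then $U\in\cH^{2+\alpha}$. The same holds locally in $D$, up to $\tau=0$, without any boundary or compatibility condition.
\item[(P4)] If $k$ is continuous, $\nabla k$ and $S$ are bounded, and $U_0\in C^2$, then $U_\tau,\nabla^2U\in L^p$ for all $p<\infty$. In particular, $\nabla U$ is continuous on the closed cylinder.
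\end{enumerate}
The bounds depend only on the norms in the hypotheses and on an upper bound for $\tau_1$. In (P1) and (P2), the bounds for $\tau\ge\tau'>0$ depend on $U_0$ only through $\sup|U_0|$, with constants depending on $\tau'$.

\end{document}
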